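\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{\bf The homotopy type of based and free loop spaces at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theor}{Theorem}[section]
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lem}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{ex}[theor]{Example}
\newtheorem{propriete}[theor]{Property}

\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\QED}{\hfill$\square$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Map}{\mathrm{Map}}
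\newcommand{\colim}{\operatorname{colim}}

\begin{document}
\maketitle
\begin{abstract}
Let $X$ be a simply connected finite complex of dimension $n$ and $p$ a
prime with $n\leq 2p-3$. McGibbon and Wilkerson proved that if $X$ is
rationally elliptic then, at almost all primes, $\Omega X$ is a product
of odd spheres and loop spaces of odd spheres. We prove that, for an
arbitrary $X$, such a decomposition exists at $p$ if and only if
$H_*(\Omega X;\Z)$ has no $p$-torsion. This is the torsion-free case of
a conjecture of Anick. Whatever the torsion, $\Sigma^2\Omega X$ is
$p$-locally a wedge of spheres and Moore spaces. When $n\leq p-3$, the
same splitting holds for the free loop space $X^{S^1}$, and the
cohomology ring of $X^{S^1}$ lifts to stable cohomotopy. In particular,
Hochschild homology computes the $p$-local $K$-theory and complex
cobordism rings of $X^{S^1}$.
\end{abstract}

\section{Introduction}
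Let $X$ be a simply connected finite CW-complex of dimension $n$, let
$p$ be an odd prime and let $R=\Z_{(p)}$. Our subject is the $p$-local
homotopy type of the based loop space $\Omega X$ and of the free loop
space $X^{S^1}$, when $p$ is large with respect to $n$.

Rationally, both spaces are described by algebra. The space $\Omega X$
is a product of odd spheres and loop spaces of odd spheres, and the
ring $H^*(X^{S^1};\Q)$ is the Hochschild homology of a commutative
model of $X$~\cite{SV}. When $p\geq n$, the algebraic side of this
picture survives over $R$. Anick~\cite{AnickHAH} showed that the chains
on $\Omega X$ are then modelled by the enveloping algebra of a
differential graded Lie algebra $\mathbf{L}(X)$.
Menichi~\cite[Theorem 8.4]{Menichi} deduced from his description of the
cup product on free loop spaces an isomorphism of graded algebras
\begin{equation}\label{menichi}
H^*(X^{S^1};R)\cong HH_*\left(\mathcal{C}^*(\mathbf{L}(X))\right),
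\end{equation}
where $\mathcal{C}^*$ is the Cartan-Chevalley-Eilenberg complex.

These models compute homology in all degrees. They do not tell whether
the cells of the loop spaces are attached by $p$-torsion elements of
the homotopy groups of spheres. As loop spaces have cells in
arbitrarily high dimensions, no prime is large enough to exclude this
for dimension reasons.

In 1986, McGibbon and Wilkerson~\cite{MW} proved that if $X$ is
rationally elliptic, then the rational decomposition of $\Omega X$
holds at almost all primes. The Steenrod algebra then acts trivially on
$H^*(\Omega X;\Fp)$, and they asked how much of this remains true for
other finite complexes (see also~\cite{Stanton}).
Anick~\cite{AnickSingle} conjectured that, for every $X$ and almost all
$p$, the space $\Omega X$ is a product of spheres, of loop spaces of
spheres and of the torsion spaces $S^{2q+1}\{p^r\}$ and
$T^{2q+1}\{p^r\}$ of Cohen, Moore and Neisendorfer. Such decompositions
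have been obtained for particular families, among them certain
two-cones~\cite{AnickCones} and, by Stanton and Vylegzhanin~\cite{StV},
many polyhedral products. The general criterion used
in~\cite[Section 2]{StV} goes back to Baues and Anick. It applies when
$H_*(\Omega X;R)$ is torsion-free and is generated as an algebra in
degrees less than $p$. But the loop space homology of a finite complex
need not be finitely generated~\cite{Lemaire}.

Our main theorem (Theorem~\ref{main}) says that torsion is the only
obstruction: {\it if $n\leq 2p-3$, there is a $p$-local equivalence
$$\Omega X\simeq\prod_i S^{2q_i-1}\times\prod_j\Omega S^{2q'_j+1}$$
if and only if $H_*(\Omega X;\Z)$ has no $p$-torsion.}
So Anick's conjecture holds for every finite complex whose loop space
has finitely many torsion primes. In general the torsion primes may be
all the primes~\cite{AnickTorsion}, or an infinite set with infinite
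complement~\cite{FHT}. The theorem applies at each of the other large
primes. At these primes, the homotopy groups of $X$ are explicit sums
of homotopy groups of spheres, and the Milnor-Moore theorem holds over
$R$ in all degrees (Corollary~\ref{MM}). Anick~\cite{AnickMM} had proved
the latter in a range of degrees, and Scott~\cite{Scott} had proved the
version where homotopy classes are replaced by primitive elements.

The proof has three steps:
\begin{itemize}
\item The chains on $\Omega X$ form a local system of complexes over
$X$. It may have infinitely many homology groups, but its
$k$-invariants are cohomology classes of $X$. We use this to realize it
by local systems of wedges of spheres and Moore spaces.
\item The path fibration is freely generated by one point. So a single
section suffices to compare it, after two suspensions, with these
realizations.
\item This section takes its values in a James construction. Being
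defined on a complex of dimension $n$, it lies in the stage $J_{p-2}$.
This bound produces maps from $\Omega X$ to odd spheres.
\end{itemize}

In section~\ref{realization}, we carry out the first step.

In section~\ref{double}, we prove, with no hypothesis on the torsion,
that $\Sigma^2\Omega X$ is $p$-locally a wedge of spheres and Moore
spaces when $n\leq 2p-3$. Hence the reduced powers vanish on
$H^*(\Omega X;\Fp)$, which answers the question of McGibbon and
Wilkerson. One suspension is not enough in general.

In section~\ref{factors}, we prove the main theorem. We also show, in
the presence of torsion, that an indecomposable factor of $\Omega X$ is
$S^{2q-1}$, $\Omega S^{2q+1}$ or $S^{2q+1}\{p^r\}$, unless its first
homology group is finite and of odd degree. We do not classify the
remaining factors. The main theorem is false for $n=2p+1$, and we leave
the three dimensions $2p-2\leq n\leq 2p$ open.

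In section~\ref{free}, we suppose that $n\leq p-3$. We prove that
$\Sigma^2X^{S^1}$ splits in the same way, and that $H^*(X^{S^1};R)$
lifts, as a ring, to stable cohomotopy. This
extends~\eqref{menichi} to every $p$-local multiplicative cohomology
theory with torsion-free coefficients.

Several of our tools are classical. The range of degrees in
Lemma~\ref{weights} is that of Dwyer's tame homotopy
theory~\cite{Dwyer}, and separating homotopy classes by the eigenvalues
of a power map is a standard device. Lemma~\ref{toda} is known from the
work of Toda~\cite{Toda} and Stasheff~\cite{Stasheff}. The idea of
lifting algebraic diagrams of small dimension to topology is familiar
from Franke's algebraicity theorem~\cite{Franke}.

\section{Preliminaries and notation}\label{preliminaries}
Throughout, $p$ is an odd prime, $R=\Z_{(p)}$, and $\lambda$ is a
positive integer whose class generates $(\Z/p)^{\times}$. Homology and
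cohomology have coefficients in $R$ unless others are displayed. A
complex, a simplicial module or a spectrum is {\it $k$-connective} if
its homology (or homotopy) vanishes in degrees less than $k$.

We write $P^{k+1}(p^r)=S^k\cup_{p^r}e^{k+1}$. Let $H$ be a finitely
generated $R$-module and $k\geq 1$. We denote by $M(H,k)$ the finite
wedge of spaces $S^k$ and $P^{k+1}(p^r)$ having one summand for each
cyclic summand of $H$. A {\it Moore wedge} is a space equivalent to the
$p$-localization of a wedge $\bigvee_{k\geq 2}M(H_k,k)$. Any
homomorphism between the homology groups of two simply connected Moore
spaces of the same degree is induced by a map. With Whitehead's
theorem, this gives:

\begin{propriete}\label{moore}
i) Let $V$ be a simply connected $p$-local space with finitely
generated homology groups. Then $V$ is a Moore wedge if and only if,
for each $k\geq 2$, some map $M(H_k(V),k)\to V$ induces an isomorphism
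on $H_k$. In particular, a retract of a Moore wedge is a Moore wedge.

ii) If $W$ is a Moore wedge and $k\geq 2$, every homomorphism
$H_k(W)\to H$ is induced by a map $W\to M(H,k)_{(p)}$.
\end{propriete}

We use the $\infty$-categories of pointed spaces, of spectra and of
complexes of $R$-modules~\cite{Lurie}. Limits and colimits are homotopy
limits and colimits. The reduced chain functor $C$, from pointed spaces
to complexes, has a right adjoint $K$, with $\pi_iK(Q)=H_i(Q)$. The unit
$h:W\to KC(W)$ is the Hurewicz map. For a spectrum $T$, we write
$C(T)=HR\wedge T$.

A {\it local system} over a space $B$ is a functor from the
$\infty$-groupoid $B$ to one of these categories. Its values are its
{\it fibres}. A local system of pointed spaces is thus a fibration over
$B$ with a section. An object also denotes the corresponding constant
local system, and $[-,-]_B$ denotes homotopy classes of maps of local
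systems. Functors such as $C$, $K$, $\Sigma$, $p$-localization and the
homology truncations $\tau_{\geq k}$ and $\tau_{\leq k}$ are applied
fibrewise. For a map $g:A\to B$, the restriction $g^*$ has a left
adjoint $g_!$, which commutes with $C$.

Let $JW=\bigcup_mJ_mW$ be the James construction on a connected pointed
space $W$. It is naturally equivalent to $\Omega\Sigma W$~\cite{James}.
If $W$ is simply connected, the inclusion $J_mW\to JW$ is
$(2m+1)$-connected. The following facts are due to Serre
(see~\cite{Neisendorfer}).

\begin{propriete}\label{serre}
Localized at $p$, the sphere $S^{2q+1}$ is a retract of
$\Omega S^{2q+2}$. The double suspension $S^{2q-1}\to\Omega^2S^{2q+1}$
is an isomorphism in mod $p$ homology in degrees less than $2qp-2$. The
first non-zero positive stem of the $p$-local sphere spectrum $\bS$ is
in degree $2p-3$.
\end{propriete}

For a simply connected $p$-local space $W$, let $\Gamma_j(W)$ be the
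$j$-th homotopy group of the fibre of $h$. It is an $R$-module. If $W$
is $(k-1)$-connected, it is zero for $j\leq k$.

\begin{propriete}\cite{Kan,Curtis}\label{curtis}
Represent $W$ by a reduced simplicial set. Let $G$ be Kan's loop group
of $W$ and let $\gamma_sG$ be its lower central series. The
abelianization $A$ of $G$ is a simplicial free abelian group with
$A\otimes R\simeq C(W)[-1]$. Naturally in $W$, we have
$\Gamma_j(W)=\pi_{j-1}(\gamma_2G)$ and
$\gamma_sG/\gamma_{s+1}G=\Lie^s(A)$, the component of length $s$ of the
free Lie ring on $A$. The connectivity of $\gamma_sG$ tends to infinity
with $s$.
\end{propriete}

\begin{propriete}\label{decalage}
Let $U$ be a $c$-connective simplicial free $R$-module, $c\geq 1$. For
$j\geq 1$, the exterior power $\Lambda^jU$ is $(c+j-1)$-connective.
Indeed, by d\'ecalage~\cite[I.4.3.2.1]{Illusie}, it is the $j$-fold
suspension of the $j$-th derived divided power of $U[-1]$.
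\end{propriete}

\section{From local systems of complexes to local systems of spaces}
\label{realization}
This section shows that, over a base of small dimension, local systems
of complexes come from local systems of Moore wedges.

We shall consider local systems equipped with an endomorphism. These
are the functors on $B\times\mathsf{N}$, where $\mathsf{N}$ is the free
category on one endomorphism. A map of pairs
$(\cV,\psi)\to(\cW,\phi)$ is a map $g$ together with a homotopy
$g\psi\simeq\phi g$. Multiplication by $\lambda$ defines an exact
functor $Q\mapsto(Q,\lambda)$ on local systems of complexes.

\begin{defin}
A {\it scaled model} of a local system of complexes $Q$ is a local
system of pointed spaces with an endomorphism, $(\cW,\phi)$, together
with an equivalence $C(\cW,\phi)\simeq(Q,\lambda)$.
\end{defin}

A suspension is a scaled model of its chains, by the map of degree
$\lambda$ on the suspension coordinate. Also $M(H,k)$ is a scaled model
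of $H[k]$ for all $k\geq 1$. For $P^2(p^r)$, seen as the unit disc with
its boundary divided by the $p^r$-th roots of unity, use the map
$z\mapsto z^{\lambda}$.

\begin{theor}\label{realize}
Let $B$ be a simply connected finite complex of dimension at most
$2p-3$. Let $Q$ be a local system of complexes over $B$ whose homology
is finitely generated and concentrated in degrees $2\leq k\leq N$. Then
there are maps of pairs
$$*=\cW_{N+1}\to\cW_N\to\cdots\to\cW_2$$
such that
\begin{itemize}
\item[i)] $\cW_k$ is a scaled model of $\tau_{\geq k}Q$, and the maps
induce the canonical maps $\tau_{\geq k+1}Q\to\tau_{\geq k}Q$,
\item[ii)] the fibres of $\cW_k$ are Moore wedges,
\item[iii)] the cofibre of $\cW_{k+1}\to\cW_k$ is the constant local
system $M(H_kQ,k)_{(p)}$.
\end{itemize}
\end{theor}

The proof needs three lemmas.

\begin{lem}\label{lie}
Let $A$ be a $c$-connective simplicial free $R$-module, $c\geq 1$. Then
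$\Lie^s(A)$ is $\min(sc,\,c+2p-3)$-connective.
\end{lem}
\pf Put $L_s=\Lie^s(A)$, $L=\bigoplus_sL_s$ and
$c_s=\min(sc,\,c+2p-3)$. We argue by induction on $s$, the case $s=1$
being the hypothesis. A free Lie algebra has no homology in degrees
greater than one. So for $s\geq 2$, the part of length $s$ of the
Chevalley-Eilenberg complex is an exact sequence of simplicial modules
$$0\to(\Lambda^sL)_s\to\cdots\to(\Lambda^2L)_s\to L_s\to 0.$$
It suffices to show that $(\Lambda^jL)_s$ is $(c_s-j+2)$-connective for
$j\geq 2$. This module is the direct sum of the products
$\bigotimes_{i<s}\Lambda^{j_i}L_i$ with $\sum j_i=j$ and $\sum ij_i=s$.

If all the $j_i$ are less than $p$, the product is a retract of
$\bigotimes L_i^{\otimes j_i}$. It is therefore
$(\sum j_ic_i)$-connective, and $\sum j_ic_i\geq c_s$. If some
$j_i\geq p$, the product is $(c+p-1)$-connective by
Property~\ref{decalage}. In this case $j\geq p$, so
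$c+p-1\geq c_s-j+2$.\QED

For $k\geq 2$, put
$$t(k)=\min\left(k+2p-4,\ p(k-1)\right).$$

\begin{lem}\label{weights}
Let $W$ be a $(k-1)$-connected $p$-local space, $k\geq 2$, and let
$\phi$ be a pointed self-map with $C(\phi)\simeq\lambda$. Then
$\phi_*-\lambda$ is bijective on $\Gamma_j(W)$ for $j\leq t(k)$.
\end{lem}
\pf Represent $\phi$ by a self-map of a reduced Kan complex and apply
Property~\ref{curtis}. The module $\Gamma_j(W)$ has a finite
filtration, stable under $\phi_*$, whose quotients are subquotients of
the modules $\pi_{j-1}\Lie^s(A\otimes R)$, $s\geq 2$. By
Lemma~\ref{lie} with $c=k-1$, these vanish for $s\geq p$ and
$j\leq t(k)$.

The endomorphism of $A\otimes R$ induced by $\phi$ is simplicially
homotopic to $\lambda$. So $\phi$ acts on $\pi_*\Lie^s(A\otimes R)$ as
multiplication by $\lambda^s$. For $2\leq s\leq p-1$, the integer
$\lambda^s-\lambda$ is a unit of $R$.\QED

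\begin{lem}\label{lifting}
Let $B$ be a simply connected finite complex of dimension $n$. Let
$(\cW,\phi)$ be a scaled model of a local system $Q$ over $B$, with
$p$-local $(k-1)$-connected fibres, $k\geq 2$. Let $(M,\psi)$ be a
scaled model of a complex $D$, where $M$ is a finite complex of
dimension at most $e$. If $n+e\leq t(k)$, then for every map of local
systems $f:D\to Q$, the map $(D,\lambda)\to(Q,\lambda)$ defined by $f$
is induced by a map of pairs $(M,\psi)\to(\cW,\phi)$.
\end{lem}
\pf By adjunction, we are given a map of pairs
$(M,\psi)\to KC(\cW,\phi)$, and we must lift it through $h$.

The map $\phi$ is a homology equivalence, hence an equivalence. So
$(\cW,\phi)$ and $KC(\cW,\phi)$ define fibrations with section over
$B\times S^1$, and $h$ gives a map $E\to E'$ of their total spaces. Let
$T$ be the mapping torus of $\psi$. A map of pairs from $(M,\psi)$ to
one of these two targets is a map from $B\times T$ to its total space,
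over $B\times S^1$, equal to the section on
$B\times S^1\subset B\times T$. We have thus an ordinary relative
lifting problem for $E\to E'$.

Let $W$ be the fibre of $\cW$. The fibre of $E\to E'$ is simply
connected, with homotopy groups $\Gamma_j=\Gamma_j(W)$. The group
$\pi_1(E')=\Z$ acts on them through $\phi_*$. The obstructions lie in
the twisted cohomology groups
$$H^{j+1}(B\times T,B\times S^1;\Gamma_j).$$
By the Wang sequence, such a group is an extension of the kernel of
$\phi_*-\psi^*$ on $\widetilde{H}^{j+1}(B_+\wedge M;\Gamma_j)$ by its
cokernel on $\widetilde{H}^{j}(B_+\wedge M;\Gamma_j)$. For $j>n+e$, both
of these cohomology groups are zero. For $j\leq n+e$, we have
$\psi^*=\lambda$, and $\phi_*-\lambda$ is an automorphism of the
coefficients by Lemma~\ref{weights}. So all the obstruction groups
vanish.\QED

\noindent{\bf Proof of Theorem~\ref{realize}.}
Suppose that $\cW_{k+1}$ has been constructed, with $k\geq 2$. Its
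fibres are $k$-connected. Since $B$ is simply connected, the local
system of modules $H=H_kQ$ is constant. We have a cofibre sequence
$$H[k-1]\xrightarrow{\ f\ }\tau_{\geq k+1}Q\longrightarrow\tau_{\geq k}Q.$$
The complex $M=M(H,k-1)$ has dimension at most $k$, and
$$\dim B+k\leq k+2p-3=t(k+1),$$
the equality holding because $k\geq 2$. By Lemma~\ref{lifting}, $f$ is
induced by a map of pairs $M\to\cW_{k+1}$. Let $\cW_k$ be the
$p$-localization of its cofibre. Since $C$ preserves cofibres, i)
holds, and iii) is clear.

On a fibre, the map $M\to W_{k+1}$ is null-homotopic, because
$\dim M\leq k$ and $W_{k+1}$ is $k$-connected. So the fibre of $\cW_k$
is $W_{k+1}\vee M(H,k)_{(p)}$. This proves ii).\QED

\section{The double suspension of a based loop space}\label{double}
We now apply Theorem~\ref{realize} to the path fibration. Part i) of
the following theorem is the input for section~\ref{factors}.

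\begin{theor}\label{james}
Let $X$ be a simply connected finite complex of dimension at most
$2p-3$.
\begin{itemize}
\item[i)] For every $N\geq 2$, there are a Moore wedge $W$, with
reduced homology in degrees at most $N$, and a map
$$f:\Sigma\Omega X\longrightarrow J_{p-2}W$$
with the following property. The adjoint $\Sigma^2\Omega X\to\Sigma W$
of the composite of $f$ with $J_{p-2}W\to\Omega\Sigma W$ is an
isomorphism on $H_j$ for $j\leq N+1$.
\item[ii)] The space $(\Sigma^2\Omega X)_{(p)}$ is a Moore wedge.
\end{itemize}
\end{theor}
\pf i) Let $x_0$ be the base point of $X$. Let $\cP$ be the local
system over $X$ whose fibre at $x$ is the space of paths from $x_0$ to
$x$. By the Yoneda lemma, $\Map(\cP_+,\cZ)$ is the fibre of $\cZ$ at
$x_0$, for every local system of pointed spaces $\cZ$. Define $\cY$ by
the cofibre sequence
$$\cP_+\longrightarrow S^0\longrightarrow\cY,$$
where the first map sends $\cP$ to the point which is not the base
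point. The fibre of $\cY$ is equivalent to $\Sigma\Omega X$. If $\cZ$
has simply connected fibres, this sequence shows that restriction is a
bijection
\begin{equation}\label{universal}
[\cY,\cZ]_X\xrightarrow{\ \cong\ }[S^0,\cZ]_X.
\end{equation}

Put $Q=C(\cY)$. Its homology is finitely generated in each degree and
lies in degrees at least $2$. Theorem~\ref{realize} gives a scaled model
$\cW$ of $\tau_{\leq N}Q$ whose fibre $W$ is a Moore wedge. Let $\xi$ be
the composite
$$R=C(S^0)\longrightarrow Q\longrightarrow\tau_{\leq N}Q=C(\cW).$$
The scaled model $\Sigma\cW$ has $2$-connected fibres, and
$\dim X+1\leq t(3)=2p-1$. By Lemma~\ref{lifting}, $\xi[1]$ is induced by
a map $S^1\to\Sigma\cW$. Its adjoint is a section of $J\cW$ over $X$.

The inclusion $J_{p-2}W\to JW$ is $(2p-3)$-connected and
$\dim X\leq 2p-3$. So this section lifts to $J_{p-2}\cW$.
By~\eqref{universal}, the lift extends to a map $\cY\to J_{p-2}\cW$. We
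let $f$ be its value at $x_0$.

The adjoint $\Sigma\cY\to\Sigma\cW$ induces on chains, after
desuspension, a map $Q\to\tau_{\leq N}Q$ whose restriction to $R$ is
$\xi$. The truncation map has the same restriction. The two maps are
homotopic by~\eqref{universal}, applied to $\cZ=K(\tau_{\leq N}Q)$.
Evaluating at $x_0$, we obtain i).

ii) Fix $j$ and take $N\geq j$. The map
$(\Sigma^2\Omega X)_{(p)}\to\Sigma W$ is $(N+2)$-connected. So the
inclusion of the summand $M(H_j(\Sigma W),j)$ of $\Sigma W$ lifts to
$(\Sigma^2\Omega X)_{(p)}$. Now apply Property~\ref{moore} i).\QED

\begin{cor}\label{steenrod}
Let $X$ be as in Theorem~\ref{james}. The reduced powers $P^i$, $i>0$,
vanish on $H^*(\Omega X;\Fp)$. More generally, let $F$ be the homotopy
fibre of a map $Z\to X$, where $Z$ is a connected finite complex of
dimension at most $2p-4$. Then $(\Sigma^2F)_{(p)}$ is a Moore wedge, and
the reduced powers vanish on $H^*(F;\Fp)$.
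\end{cor}
\pf Reduced powers commute with suspension and vanish on Moore wedges.
For the second statement, let $X'$ be the double mapping cylinder of
$X\leftarrow Z\to X$. It satisfies the hypothesis of
Theorem~\ref{james}. The fold map $X'\to X$ has a section, and its fibre
is $\Sigma F$. So $\Omega\Sigma F$ is a retract of $\Omega X'$, and
$\Sigma^2F$ is a retract of $\Sigma^2\Omega X'$.\QED

\begin{ex}\label{sharp}
The complex $X=\Sigma\mathbb{CP}^p$ has dimension $2p+1$. By the
Bott-Samelson theorem, $H_*(\Omega X;\Z)$ is torsion-free. The generator
$x$ of $H^2(\Omega X;\Fp)$ restricts to a generator on $\mathbb{CP}^p$,
so $P^1x=x^p\neq 0$. Hence Theorem~\ref{james} and Theorem~\ref{main}
below both fail in dimension $2p+1$.
\end{ex}

\begin{ex}\label{onesusp}
Two suspensions are needed in Theorem~\ref{james} ii). Let $p\geq 5$ and
$X=J_2(P^3(p))$, a complex of dimension $6$. Let
$y\in H_1(\Omega X;\Fp)$ and $z\in H_2(\Omega X;\Fp)$ be the primitive
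classes coming from $P^2(p)$, with $\beta z=y$. The multiplication
$P^3(p)\times P^3(p)\to X$ shows that $yz=zy$ and $y^2=0$. So
$\beta(yz^{p-1})=0$.

Suppose that $\Sigma\Omega X$ is a Moore wedge. Then there is a map
$g:\Omega X\to\Omega P^3(p)$ inducing an isomorphism on $H_1$. Let $a$
generate $H^1(\Omega P^3(p);\Fp)$ and put $b=\beta a$. The mod $p$
homology of $\Omega P^3(p)$ is a primitively generated tensor algebra,
acyclic for $\beta$. Therefore $\beta(ab^{p-1})=b^p=0$, and $ab^{p-1}$ is
in the image of $\beta$. So $g^*(ab^{p-1})$ vanishes on $yz^{p-1}$. But
since $y$ and $z$ are primitive, its value is a unit times $(p-1)!$, a
contradiction.
\end{ex}

\section{The factors of a based loop space}\label{factors}
In this section, $X$ is a simply connected finite complex of dimension
at most $2p-3$, and $G=\Omega X_{(p)}$. For $k\geq 1$, we put
$$E_k=\begin{cases}
S^k_{(p)}&\text{if $k$ is odd,}\\
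\Omega S^{k+1}_{(p)}&\text{if $k$ is even.}
\end{cases}$$
We denote by $S^{2q+1}\{p^r\}$ the homotopy fibre of the self-map of
degree $p^r$ of $S^{2q+1}_{(p)}$.

\begin{theor}\label{main}
The group $H_*(\Omega X;\Z)$ has no $p$-torsion if and only if
$$G\simeq\prod_{k\geq 1}E_k^{\,b_k}$$
for some integers $b_k$. In this case
$b_k=\dim\pi_{k+1}(X)\otimes\Q$.
\end{theor}

We will deduce it from a statement which allows torsion.

\begin{theor}\label{retract}
Let $Y$ be a non-contractible retract of $G$, and let $H_k(Y)$ be its
first non-zero reduced homology group.
\begin{itemize}
\item[i)] If $H_k(Y)$ has a summand $R$, then $Y\simeq E_k\times Y'$ for
some space $Y'$.
\item[ii)] If $k=2q$ and $H_k(Y)$ has a summand $\Z/p^r$, then
$Y\simeq S^{2q+1}\{p^r\}\times Y'$ for some space $Y'$.
\end{itemize}
\end{theor}

The next lemma is the reason for the bound $p-2$ in
Theorem~\ref{james}. It is classical, and we give the proof for
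completeness.

\begin{lem}\label{toda}
Let $q\geq 1$ and $1\leq m\leq p-2$. There is a map
$$\rho:\Omega J_m(S^{2q})\longrightarrow S^{2q-1}_{(p)}$$
inducing an isomorphism on $H_{2q-1}$. If $\underline{d}$ denotes a map
of degree $d$, then
$\rho\circ\Omega J_m(\underline{d})\simeq\underline{d}\circ\rho$.
\end{lem}
\pf Write $J_m=J_m(S^{2q})$ and $D=2q(m+1)$. Let $w:S^{D-1}\to J_m$ be
the attaching map of the top cell of $J_{m+1}$, and let $F$ be its
homotopy fibre. By the Blakers-Massey theorem, $F\to\Omega J_{m+1}$ is
$(D-1)$-connected. So is $\Omega J_{m+1}\to\Omega^2S^{2q+1}$. Since
$D\leq 2q(p-1)$, Property~\ref{serre} shows that $F$ has the mod $p$
cohomology of $S^{2q-1}$ in degrees at most $D-2$.

Consider the mod $p$ Serre spectral sequence of $F\to S^{D-1}\to J_m$.
We have $H^*(J_m;\Fp)=\Fp[x]/x^{m+1}$, and a generator $y$ of
$H^{2q-1}(F;\Fp)$ transgresses to $x$. The two lowest rows lie in total
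degrees at most $D-1$. The class $x^my$, of degree $D-1$, survives.
Suppose that $F$ has cohomology in some degree $i>2q-1$, and take $i$
minimal. Then $i\geq D-1$, so a non-zero class of $H^i(F;\Fp)$ supports
no differential. It survives too, which is impossible since the total
space is a sphere.

Thus $F$ has the mod $p$ cohomology of $S^{2q-1}$. The connecting map
$\Omega J_m\to F$ is an isomorphism on $\pi_{2q-1}$, and $F$ is
nilpotent of finite type. So $F_{(p)}\simeq S^{2q-1}_{(p)}$, and we let
$\rho$ be the connecting map followed by localization.

The map $J_{m+1}(\underline{d})$ acts on $\pi_D(J_{m+1},J_m)=\Z$. Hence
$J_m(\underline{d})\circ w\simeq w\circ\delta$ for a self-map $\delta$ of
$S^{D-1}$. This square induces a self-map of $F$ which is compatible
with the connecting map. Its degree on $H_{2q-1}$ is $d$.\QED

\begin{lem}\label{maps}
i) Let $k\geq 1$. Every homomorphism $H_k(G)\to R$ is induced by a map
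$G\to E_k$, for a suitable identification $H_k(E_k)\cong R$.

ii) Let $q\geq 1$. Every homomorphism $H_{2q}(G)\to\Z/p^r$ is induced by
a map $G\to S^{2q+1}\{p^r\}$, for a suitable identification
$H_{2q}(S^{2q+1}\{p^r\})\cong\Z/p^r$.
\end{lem}
\pf Put $m=p-2$. Let $a:H_k(G)\to H$ be a homomorphism to a cyclic
module, and let $M=M(H,k+1)_{(p)}$. Apply Theorem~\ref{james} i) with
$N=k+1$. It identifies $H_{k+1}(W)$ with $H_k(G)$. By
Property~\ref{moore} ii), there is a map $W\to M$ inducing $a$. Composing
$f$ with $J_mW\to J_mM$ and taking the adjoint, we obtain
$$g:G\longrightarrow\Omega J_mM.$$
The composite of $g$ with $\Omega J_mM\to\Omega^2\Sigma M$ is the double
adjoint of $\Sigma^2G\to\Sigma W\to\Sigma M$. Hence $g$ induces $a$ on
$H_k$, where $H_k(\Omega J_mM)=H_k(\Omega^2\Sigma M)=H$. It remains to
map $\Omega J_mM$ to the required space, isomorphically on $H_k$.

i) Here $M=S^{k+1}_{(p)}$. If $k$ is odd, use the map $\rho$ of
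Lemma~\ref{toda}. If $k$ is even, loop the composite
$J_mM\to\Omega S^{k+2}_{(p)}\to S^{k+1}_{(p)}$ given by
Property~\ref{serre}.

ii) Here $M=P^{2q+2}(p^r)$. Let $\pi:M\to S^{2q+2}$ be the pinch map.
Since $\underline{p^r}\circ\pi$ is null-homotopic, Lemma~\ref{toda} shows
that $\underline{p^r}\circ\rho\circ\Omega J_m(\pi)$ is null-homotopic. So
$\rho\circ\Omega J_m(\pi)$ lifts to a map
$\Omega J_mM\to S^{2q+1}\{p^r\}$. The restriction of this lift to
$P^{2q+1}(p^r)$ is non-zero on $H_{2q+1}(-;\Fp)$. The $r$-th Bockstein
then shows that it is non-zero on $H_{2q}(-;\Fp)$. It is therefore an
isomorphism on $H_{2q}=\Z/p^r$.\QED

\begin{propriete}\label{atomic}
Let $E$ be $E_k$, or $S^{2q+1}\{p^r\}$ with $k=2q$. A self-map of $E$
which is an isomorphism on $H_k$ is an equivalence.

For a sphere this is clear. For $\Omega S^{2q+1}$, the cohomology is a
torsion-free divided power algebra on one generator. For
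$S^{2q+1}\{p^r\}$, the reduced mod $p$ cohomology has dimension one in
the degrees $2qj$ and $2qj+1$, $j\geq 1$, and is zero
otherwise~\cite{CMN,Neisendorfer}. The $r$-th Bockstein is an
isomorphism $H^{2qj}\to H^{2qj+1}$, and multiplication by the generator
of degree $2q+1$ is an isomorphism $H^{2q(j-1)}\to H^{2qj+1}$. One
concludes by induction on $j$.
\end{propriete}

\noindent{\bf Proof of Theorem~\ref{retract}.}
As a retract of $G$, the space $Y$ is a connected $p$-local H-space. So
$\pi_k(Y)=H_k(Y)$. Let $E$ be $E_k$ in case i) and $S^{2q+1}\{p^r\}$ in
case ii).

We first construct a map $i:E\to Y$ which sends $H_k(E)$ isomorphically
onto the given summand. A generator of the summand gives a map
$A\to Y$, with $A=S^k$ in case i) and $A=P^{2q+1}(p^r)$ in case ii).
This is enough if $k$ is odd. Otherwise, extend $A\to Y\to G$ to a loop
map $\Omega\Sigma A\to G$, and compose with the retraction $G\to Y$. In
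case i) we are done. In case ii), precompose with the map
$S^{2q+1}\{p^r\}\to\Omega P^{2q+2}(p^r)$ defined by the cofibre sequence
of $\underline{p^r}$. It is an isomorphism on $H_{2q}$ by the
Blakers-Massey theorem.

Now apply Lemma~\ref{maps} to the composite of $H_k(G)\to H_k(Y)$ with
the projection onto the summand, and restrict the resulting map to $Y$.
We obtain $g:Y\to E$ such that $gi$ is an isomorphism on $H_k$. By
Property~\ref{atomic}, $gi$ is an equivalence. Let $Y'$ be the homotopy
fibre of $g$. The product of $i$ and of the map $Y'\to Y$ is a map
$E\times Y'\to Y$ which is an isomorphism on homotopy groups.\QED

\noindent{\bf Proof of Theorem~\ref{main}.}
A product of spaces $E_k$ has torsion-free homology. Conversely, suppose
that $H_*(G)$ is torsion-free. Then so is the homology of every retract
of $G$. By repeated use of Theorem~\ref{retract} i), we obtain
decompositions
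$$G\simeq E_{k_1}\times\cdots\times E_{k_i}\times Y_i,
\qquad Y_{i-1}\simeq E_{k_i}\times Y_i,$$
where $k_i$ is the degree of the first reduced homology group of
$Y_{i-1}$. Since $H_*(G)$ is finitely generated in each degree, either
some $Y_i$ is contractible or the connectivity of $Y_i$ tends to
infinity. In both cases, the projections define an equivalence
$G\to\prod_iE_{k_i}$. The value of $b_k$ follows, since $E_k$ is
rationally $K(\Q,k)$.\QED

\begin{cor}\label{MM}
Suppose that $H_*(\Omega X;\Z)$ has no $p$-torsion. Then, for all
$j\geq 1$,
$$\pi_{j+1}(X)\otimes R\cong\bigoplus_k\pi_j(E_k)^{b_k}.$$
Moreover, let $L$ be the Lie algebra $\pi_*(\Omega X)\otimes R$ modulo
torsion. The Hurewicz map induces an isomorphism of Hopf algebras
$UL\cong H_*(\Omega X;R)$.
\end{cor}
\pf The first statement is immediate. The bottom spheres of the factors
$E_{k_i}$ give a basis $(x_i)$ of $L$. Let $e_i:E_{k_i}\to G$ be $x_i$ if
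$k_i$ is odd, and its extension to a loop map if $k_i$ is even. The
ordered product of the $e_i$ is a map $e$ from the weak product
$\prod E_{k_i}$ to $G\simeq\prod E_{k_i}$.

This self-map is the identity on rational homotopy, hence on the
indecomposables of the rational cohomology. So it is unipotent on each
$H^j(G;\Q)$, and it is an automorphism of the lattice $H^j(G)$. Thus $e$
is an equivalence. This means that the ordered monomials in the
Hurewicz images of the $x_i$, with exponents at most one in odd
degrees, form a basis of $H_*(G)$. The same monomials in the $x_i$ span
$UL$.\QED

\section{The cohomology rings of the free loop space}\label{free}
For a space or a spectrum $Z$, we denote by $\pi^*(Z)$ its stable
cohomotopy with values in the $p$-local sphere spectrum $\bS$
(unreduced, in the case of a space).

\begin{theor}\label{freeloop}
Let $X$ be a simply connected finite complex of dimension $n\leq p-3$.
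\begin{itemize}
\item[i)] The space $(\Sigma^2X^{S^1})_{(p)}$ is a Moore wedge. In
particular, the reduced powers vanish on $H^*(X^{S^1};\Fp)$.
\item[ii)] The Hurewicz map $\pi^*(X^{S^1})\to H^*(X^{S^1};R)$ has a
section $s$ which is a morphism of graded rings.
\end{itemize}
\end{theor}

We fix some notation for the proof. Put $B=X\times X$ and let
$\Delta:X\to B$ be the diagonal. Let $\cP=\Delta_!(*)$ be the local
system over $B$ whose fibre at $(x,y)$ is the space of paths from $x$ to
$y$. The total space of $\Delta^*\cP$ is $X^{S^1}$. Put
$$\cY=S^2\wedge\cP_+=\Delta_!S^2,\qquad Q=C(\cY).$$

Let $N\geq 2$. Since $\dim B\leq 2p-6$, Theorem~\ref{realize} applies to
$\tau_{\leq N}Q$ and gives a tower $(\cW_k)$. The truncation map of $Q$
is adjoint to a map $R[2]\to\Delta^*C(\cW_2)$ over $X$. As
$n+2\leq p=t(2)$, Lemma~\ref{lifting} realizes the latter by a map
$S^2\to\Delta^*\cW_2$. Its adjoint
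\begin{equation}\label{comparison}
\cY\longrightarrow\cW_2
\end{equation}
induces the truncation map on chains.

\medskip
\noindent{\bf Proof of Theorem~\ref{freeloop} i).}
We check the condition of Property~\ref{moore} i) in each degree $j$.
Put $V=(\Sigma^2X^{S^1})_{(p)}$ and $M=M(H_j(V),j)$. Note that, $R$ being
a principal ideal domain, any complex $D$ receives a map from
$H_j(D)[j]$ inducing the identity on $H_j$.

Suppose that $j\leq n+2$. The space $V$ is a $2$-connected suspension,
and $j+1\leq t(3)$. Lemma~\ref{lifting}, over a point, gives the required
map $M\to V$.

Suppose that $j\geq n+3$. Take $N=j+1$ and put
$V_k=\colim_X\Delta^*\cW_k$, the colimit being taken in pointed spaces.
This is a $(k-1)$-connected $p$-local space, and a scaled model of its
chains. The map~\eqref{comparison} induces an $(N+1)$-connected map
\begin{equation}\label{total}
(S^2\wedge X^{S^1}_+)_{(p)}\longrightarrow V_2.
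\end{equation}
Let $k=j-n\geq 3$. The cofibre of $C(V_k)\to C(V_2)$ is
$\colim_X\Delta^*\tau_{\leq k-1}Q$. Its homology lies in degrees at most
$k-1+n=j-1$. Therefore
$$H_j(V_k)\cong H_j(V_2)\cong H_j(V).$$
We have $j+1=k+n+1\leq t(k)$. By Lemma~\ref{lifting}, there is a map
$M\to V_k$ which is an isomorphism on $H_j$. Its composite with
$V_k\to V_2$ lifts through~\eqref{total}. It remains to project
$S^2\wedge X^{S^1}_+$ onto $\Sigma^2X^{S^1}$.\QED

For ii), we work with local systems of $p$-local spectra. Let
$\cF=\Delta_!\bS$ be the $p$-local suspension spectrum of $\cP_+$. For
each $N\geq 0$, take the tower of $\tau_{\leq N+2}Q$ and the
map~\eqref{comparison}, pass to suspension spectra, and desuspend twice.
We obtain
$$0=\cV^N_{N+1}\to\cdots\to\cV^N_0=\cV^N
\qquad\text{and}\qquad\cF\to\cV^N.$$
Here $C(\cV^N_k)=\tau_{\geq k}\tau_{\leq N}C(\cF)$, and $\cF\to\cV^N$
induces the truncation on chains. The quotient
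$M_k=\cV^N_k/\cV^N_{k+1}$ is a constant Moore spectrum, with cells in
dimensions $k$ and $k+1$. We put $\cV^N_k=\cV^N$ for $k<0$.

\begin{lem}\label{factorization}
Let $\cT$ be $\bS$, or $\cV^i$ with $i\leq N$, or $\cV^i\wedge\cV^j$ with
$i+j+1\leq N$. Every map $g:\cF\to\cT$ factors through $\cF\to\cV^N$.
\end{lem}
\pf In each case $\cT$ has homology in degrees at most $N$. Moreover it
has a tower $(\cT_k)_{k\in\Z}$, equal to $\cT$ for $k\leq 0$, such that
$\cT_k$ is $k$-connective and $\cT/\cT_k$ has homology in degrees at
most $k$. For the smash product, take
$\cT_k=\colim_{a+b\geq k}\cV^i_a\wedge\cV^j_b$. Its successive quotients
are the spectra $\bigvee_{a+b=k}M_a\wedge M_b$, whose homology lies in
degrees $k$ and $k+1$.

The map $C(g)$ factors through a map
$\gamma:C(\cV^N)=\tau_{\leq N}C(\cF)\to C(\cT)$. The map
$C(\cT_{k-1})\to C(\cT)$ becomes an equivalence after applying
$\tau_{\geq k}$. So $\gamma$ underlies a map of towers
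$$\cV^N_k\to C(\cV^N_k)\to\tau_{\geq k}C(\cT)\simeq
\tau_{\geq k}C(\cT_{k-1})\to HR\wedge\cT_{k-1}.$$
Let $I$ be the fibre of $\bS\to HR$. It is $(2p-3)$-connective. The
obstruction to lifting this map of towers to $(\cT_{k-1})_k$ is a map of
towers from $(\cV^N_k)_k$ to $(\Sigma I\wedge\cT_{k-1})_k$.

The tower $(\cV^N_k)_k$ is a finite iterated extension of the towers
which equal $M_l$ for $k\leq l$ and zero for $k>l$. The maps from such a
tower to our target form the group
$[M_l,\Sigma I\wedge\cT_{l-1}]_B$. This group is zero, because
$\Sigma I\wedge\cT_{l-1}$ is $(l+2p-3)$-connective, whereas
$\dim B+l+1\leq l+2p-5$. So the lift exists. At level $0$, it is a map
$g':\cV^N\to\cT$ with $C(g')\simeq\gamma$.

The composite $\cF\to\cV^N\xrightarrow{g'}\cT$ and the map $g$ agree on
chains. Their difference therefore comes from
$[\cF,I\wedge\cT]_B=[\bS,I\wedge\Delta^*\cT]_X$. This group is zero since
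$n<2p-3$.\QED

\noindent{\bf Proof of Theorem~\ref{freeloop} ii).}
Put $Z^N=\colim_X\Delta^*\cV^N$. It is a finite $p$-local spectrum of
dimension at most $N+n+1$. The map $\Sigma^{\infty}X^{S^1}_+\to Z^N$ is an
isomorphism on $H^j$ for $j\leq N$.

Let $N$ be $j$ or $j+1$. Then $\dim Z^N<j+2p-3$, so
$\pi^j(Z^N)\to H^j(Z^N)$ is bijective. Hence, for each
$a\in H^j(X^{S^1})$, there is exactly one class of $\pi^j(X^{S^1})$ which
factors through $Z^N$ and has Hurewicz image $a$. By
Lemma~\ref{factorization}, a class which factors through $Z^j$ factors
through $Z^{j+1}$. So the two values of $N$ give the same class, which we
call $s(a)$. The map $s$ is additive. The unit of $\pi^0(X^{S^1})$ is
induced by a map $\cF\to\bS$, so it factors through $Z^0$, and $s(1)=1$.

Let $a\in H^i(X^{S^1})$ and $b\in H^j(X^{S^1})$. The diagonal of $\cP$
gives a map $g:\cF\to\cF\wedge\cF\to\cV^i\wedge\cV^j$. The product
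$s(a)s(b)$ is the composite
$$\Sigma^{\infty}X^{S^1}_+\longrightarrow
\colim_X\Delta^*(\cV^i\wedge\cV^j)\longrightarrow Z^i\wedge Z^j
\longrightarrow\Sigma^{i+j}\bS,$$
in which the first map is induced by $g$. By Lemma~\ref{factorization},
this class factors through $Z^{i+j+1}$. Its Hurewicz image is $ab$. It is
therefore equal to $s(ab)$.\QED

Let $E$ be a $p$-local homotopy commutative ring spectrum, with
coefficient ring $E^*$. For a graded $R$-algebra $H^*$, we denote by
$H^*\widehat{\otimes}E^*$ the graded algebra which is
$\prod_jH^j\otimes_RE^{k-j}$ in degree $k$.

\begin{cor}\label{generalized}
Let $X$ be a simply connected finite complex of dimension at most $p-3$.
If $E^*$ is torsion-free, there are isomorphisms of graded
$E^*$-algebras
$$E^*(X^{S^1})\cong H^*(X^{S^1};R)\widehat{\otimes}E^*
\cong HH_*\left(\mathcal{C}^*(\mathbf{L}(X))\right)\widehat{\otimes}E^*.$$
This applies to $p$-local complex $K$-theory, to $p$-local complex
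cobordism and to Brown-Peterson cohomology.
\end{cor}
\pf The module $E^*$ is flat over $R$ and $X^{S^1}$ is of finite type. So
the second page of the Atiyah-Hirzebruch spectral sequence is
$H^*(X^{S^1})\otimes_RE^*$. For $a\in H^j(X^{S^1})$ and $e\in E^*$, the
class $s(a)e$ has skeletal filtration at least $j$ and represents
$a\otimes e$. Hence the spectral sequence collapses, and $E^*(X^{S^1})$
is complete and separated for the skeletal filtration.

The morphism of algebras $a\otimes e\mapsto s(a)e$ is an isomorphism on
the associated graded modules. It therefore extends to the first
isomorphism. The second one is~\eqref{menichi}.\QED

\end{document}
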